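\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\ess}{\mathrm{ess}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title{Boundary flatness and compactness of the double layer potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the bounded sets on which the harmonic double layer potential, or Neumann--Poincar\'e operator, is compact. For a set of finite perimeter, it is compact on $L^p$ if and only if the set is a vanishing chord-arc domain. For a measurable set in $\R^n$, $n\ge3$, it is compact on the energy space if and only if the set is a vanishing Reifenberg flat domain. No density or connectivity condition is assumed. In the second case we also characterize the Schatten classes. The eigenvalues are never $o(j^{-1/(n-1)})$, and they are $O(j^{-1/(n-1)})$ exactly on vanishing chord-arc domains whose normal is in $W^{1,n-1}$.
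\end{abstract}

\section{Introduction}

Fredholm's solution of the Dirichlet problem in a smooth domain $\Omega\subset\R^n$ rests on the compactness of the double layer potential
\begin{equation}\label{K}
Kf(x)=\mathrm{p.v.}\ \frac1\omega\int_{\partial\Omega}\frac{\nu(y)\cdot(y-x)}{|x-y|^n}f(y)\,d\sigma(y).
\end{equation}
Here $\sigma$ is surface measure, $\nu$ is the outer normal, and $\omega$ is the area of the unit sphere. A corner destroys compactness, and it is a classical problem to find the domains on which it survives. Compactness on $L^p(\sigma)$ was proved for $C^1$ domains by Fabes, Jodeit and Rivi\`ere \cite{FJR}, for graphs with gradient in VMO by Hofmann \cite{Ho}, and for vanishing chord-arc domains by Hofmann, Mitrea and Taylor \cite{HMT}. The last paper also has a converse. It assumes that the boundary is Ahlfors regular, that a two-sided local John condition holds, and that not only $K$ but also all the commutators of $\nu$ with the Riesz transforms are compact. See \cite{Se} and \cite{M5} for quantitative results of the same kind. These works leave open whether compactness of $K$ alone determines the geometry.

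The other natural space for $K$ is the energy space, where it is self-adjoint and its eigenvalues are those of Poincar\'e's variational problem \cite{KPS}. For Jordan curves these eigenvalues are, up to sign and normalization, the singular values of the Grunsky operator. Compactness then corresponds to asymptotically conformal curves, and the Hilbert--Schmidt class to Weil--Petersson curves \cite{Jo,TT}, which Bishop \cite{Bi} described by $\beta$-numbers. This theory depends on conformal mapping. In $\R^3$, Miyanishi \cite{Mi} proved a Weyl law of order $j^{-1/2}$ for $C^{2,\alpha}$ surfaces, and upper bounds for $C^{1,\alpha}$ surfaces are in \cite{FKM}. To our knowledge, neither compactness nor any rate of decay has been characterized for $n\ge3$.

The purpose of this paper is to settle both compactness problems without background hypotheses. If $\Omega$ has finite perimeter, we let $\sigma$ be $\mathcal H^{n-1}$ on the reduced boundary $\partial^*\Omega$. A \emph{double layer operator} is a bounded operator $K$ on $L^p(\sigma)$ such that $\int gKf\,d\sigma$ is given by the kernel in \eqref{K} whenever $f,g$ are bounded with disjoint compact supports. We write $\|\cdot\|_\ess$ for the distance to the compact operators. The asymptotic flatness $\theta(\Omega)$ and the asymptotic mean oscillation $\osc(\nu)$ are introduced in Definitions \ref{d:flat} and \ref{d:ca}.

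\begin{theorem}\label{t:Lp}
Let $n\ge2$, $1<p<\infty$, and let $\Omega\subset\R^n$ be a bounded set of positive measure and finite perimeter. Then $\Omega$ has a compact double layer operator on $L^p(\sigma)$ if and only if it is a vanishing chord-arc domain.

Moreover, there are $\varepsilon_0,C>0$, depending only on $n$ and $p$, such that if a double layer operator satisfies $\|K\|_\ess<\varepsilon_0$, then $\sigma$ is Ahlfors regular and
\[
\theta(\Omega)+\osc(\nu)\le C\|K\|_\ess .
\]
\end{theorem}

The ``if'' part is the theorem of \cite{HMT} mentioned above.

On the energy space even finite perimeter is unnecessary. Let $n\ge3$, and let $\dot H^1\subset L^{2n/(n-2)}$ be the completion of $C_c^\infty(\R^n)$ in the norm $\|u\|=\|\nabla u\|_{L^2}$. Define a self-adjoint contraction $T$ on $\dot H^1$ by
\[
\langle Tu,u\rangle=\int_\Omega|\nabla u|^2-\int_{\R^n\setminus\Omega}|\nabla u|^2 .
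\]
Let $Z^+$ consist of the functions that vanish a.e.\ outside $\Omega$, and $Z^-$ of those that vanish a.e.\ in $\Omega$. Then $T=\pm1$ on $Z^\pm$. The \emph{energy space} and the \emph{Neumann--Poincar\'e operator} are
\[
\E=(Z^+\oplus Z^-)^\perp,\qquad N=T|_\E .
\]
For a Lipschitz domain the trace identifies $\E$ with $H^{1/2}(\partial\Omega)$, and Green's formula gives $N=-2K$.

\begin{theorem}\label{t:energy}
Let $n\ge3$ and let $\Omega\subset\R^n$ be a bounded measurable set of positive measure. Then $N$ is compact if and only if $\Omega$ is a vanishing Reifenberg flat domain.

Moreover, there are $\varepsilon_0,C>0$, depending only on $n$, such that if either $\|N\|_\ess$ or $\theta(\Omega)$ is less than $\varepsilon_0$, then
\[
C^{-1}\theta(\Omega)\le\|N\|_\ess\le C\theta(\Omega).
\]
\end{theorem}

When $N$ is compact, list its eigenvalues so that $|\lambda_1|\ge|\lambda_2|\ge\cdots$. Let $\theta_1\ge\theta_2\ge\cdots$ be the flatness numbers of the boundary over all dyadic scales and locations (Definition \ref{d:net}).

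\begin{theorem}\label{t:schatten}
In the setting of Theorem \ref{t:energy}, suppose that $N$ is compact, and let $2\le q<\infty$. Then for all $m$,
\begin{equation}\label{compare}
C^{-1}\sum_{j\le m}\theta_j^q-C_\Omega\le\sum_{j\le m}|\lambda_j|^q\le C\sum_{j\le m}\theta_j^q+C_\Omega,
\end{equation}
where $C=C(n,q)$ and $C_\Omega$ does not depend on $m$. In particular $N$ is in the Schatten class $S_q$ if and only if $\sum\theta_j^q<\infty$. Furthermore,
\begin{equation}\label{universal}
\limsup_{j\to\infty}j^{1/(n-1)}|\lambda_j|\ge c(n)>0 .
\end{equation}
\end{theorem}

Thus no set has a faster order of decay than a ball. The last theorem identifies the sets that attain this order.

\begin{theorem}\label{t:critical}
In the setting of Theorem \ref{t:energy}, the following are equivalent.
\begin{enumerate}
\item[(i)] $N$ is compact and $|\lambda_j|=O(j^{-1/(n-1)})$.
\item[(ii)] $\Omega$ is a vanishing chord-arc domain, and there is $g\in L^{n-1}(\sigma)$ such that
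\[
|\nu(x)-\nu(y)|\le|x-y|\,(g(x)+g(y))\quad\text{for $\sigma$-a.e.\ $x$ and $y$.}
\]
\end{enumerate}
\end{theorem}

The inequality in (ii) is Haj{\l}asz's formulation of $\nu\in W^{1,n-1}$. In $\R^3$ it says that the second fundamental form is square integrable.

The method comes from the work of Toro and Zhao \cite{TZ} on elliptic measure. They rescale about moving boundary points, show that the hypothesis passes to a rigid limiting problem, and carry the geometry of the limits back to the domain at all small scales. We follow this scheme with a different hypothesis. A compact operator disappears under such a pseudo blow-up, so the limit is a set whose double layer potential is zero. As in \cite{TZ}, the scale below which the conclusions hold depends on $\Omega$.

Unlike \cite{TZ}, we have no corkscrew points or density bounds, so the rescaled sets could degenerate into a fine mixture or carry unbounded area. We divide the kernel by $|x-y|^{-n}$ using a Fourier expansion, a device of Janson \cite{Ja}. This produces affine functions that almost vanish on the boundary. Degenerate limits are then excluded by connectedness arguments of the type used by Preiss \cite{Pr} and by Kenig and Toro \cite{KT2}.

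The upper bounds adapt Ahlfors's reflection argument \cite{Ah} and the standard trace estimate for Toeplitz operators \cite{Lu}. The comparison of singular values with dyadic oscillations, and the appearance of a Sobolev space at the endpoint, are modelled on the theory of commutators \cite{RS,CST,Fr}.

\section{Preliminaries}

Throughout, $\Omega$ is bounded and measurable with $|\Omega|>0$, and sets that differ by a null set are identified. Unless stated otherwise, $c$ and $C$ depend only on $n$ and the exponents $p,q$. For unit vectors, $|a\wedge b|=(1-(a\cdot b)^2)^{1/2}$; this quantity obeys the triangle inequality. Standard facts about sets of finite perimeter can be found in \cite{AFP}.

Let $\Omega^+$ be the union of the open balls $B$ with $|B\setminus\Omega|=0$, and $\Omega^-$ the union of those with $|B\cap\Omega|=0$. We call $\Omega^\pm$ the \emph{phases}. The nonempty compact set $\Sigma=\R^n\setminus(\Omega^+\cup\Omega^-)$ serves as the boundary. A connected set that misses $\Sigma$ lies in one phase. If $\Omega$ has finite perimeter, then $\Sigma$ is the closure of $\partial^*\Omega$.

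\begin{defn}\label{d:flat}
For $x\in\Sigma$, let $\theta(x,r)$ be the least $t\in[0,1]$ for which some unit vector $e=e(x,r)$ satisfies
\[
\{y\in B(x,r):(y-x)\cdot e<-tr\}\subset\Omega^+,\qquad \{y\in B(x,r):(y-x)\cdot e>tr\}\subset\Omega^- .
\]
Put $\theta(\Omega)=\limsup_{r\to0}\sup_{x\in\Sigma}\theta(x,r)$. We call $\Omega$ a \textbf{vanishing Reifenberg flat domain} if $\theta(\Omega)=0$. We say that $\Omega$ is \textbf{flat below} $r_0\in(0,1]$ if $\theta(x,r)\le\eta_0$ for all $x\in\Sigma$ and $r\le r_0$. Here $\eta_0=\eta_0(n)$ is a sufficiently small constant.
\end{defn}

Domains need not be connected. If $\Omega$ is flat below $r_0$, then $\Sigma$ is porous. Hence $|\Sigma|=0$, $\Omega=\Omega^+$ a.e., and $\Sigma=\partial\Omega^\pm$. If in addition the perimeter is finite, the relative isoperimetric inequality gives
\begin{equation}\label{lowerAR}
\sigma(B(x,r))\ge cr^{n-1}\qquad(x\in\Sigma,\ r\le r_0).
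\end{equation}
Two vectors that are admissible for the same $t$ in Definition \ref{d:flat} differ by at most $2t$. It follows that if $x,y\in\Sigma$ and $B(y,s)\subset B(x,r)$, then
\begin{equation}\label{nested}
\theta(y,s)\le\frac{2r}s\theta(x,r),\qquad|e(y,s)-e(x,r)|\le\frac{4r}s\theta(x,r).
\end{equation}

\begin{defn}\label{d:ca}
Let $\Omega$ have finite perimeter. We say that $\sigma$ is \textbf{Ahlfors regular} if $r^{1-n}\sigma(B(x,r))$ lies between two positive constants for $x\in\Sigma$ and $r\le1$. Put
\[
\osc(\nu)=\limsup_{r\to0}\ \sup_{x\in\Sigma}\ \inf_{a\in\R^n}\fint_{B(x,r)}|\nu-a|\,d\sigma .
\]
We call $\Omega$ a \textbf{vanishing chord-arc domain} if $\sigma$ is Ahlfors regular and $\theta(\Omega)=\osc(\nu)=0$.
\end{defn}

These are the regular Semmes--Kenig--Toro domains of \cite{HMT}. We use two known facts about them.

\begin{theorem}\label{t:known}
Let $\Omega$ be a vanishing chord-arc domain.
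\begin{enumerate}
\item[(a)] \cite{HMT} The principal value \eqref{K} defines a compact operator on $L^p(\sigma)$ for $1<p<\infty$.
\item[(b)] \cite{TaT} For every Lipschitz function $F$ on $\Sigma$, every $x\in\Sigma$ and all small $r$,
\[
\inf_a\fint_{B(x,r)}|F-a|\,d\sigma\le C_\Omega\,r\fint_{B(x,C_\Omega r)}\Lip F\,d\sigma ,
\]
where $\Lip F$ is the pointwise Lipschitz constant of $F$ on $\Sigma$.
\end{enumerate}
\end{theorem}

Part (b) is proved in \cite{TaT} for boundaries of two-sided chord-arc domains. By Reifenberg's theorem and \cite{KT1}, each of the finitely many components of $\Sigma$ is such a boundary.

\begin{defn}\label{d:net}
For each $k\ge0$ choose a maximal $2^{-k}$-separated set $\{x_Q\}_{Q\in\D_k}$ in $\Sigma$. Let $\D$ be the disjoint union of the $\D_k$. For $Q\in\D_k$ put
\[
r_Q=2^{-k},\quad B_Q=B(x_Q,4r_Q),\quad\theta_Q=\theta(x_Q,4r_Q),\quad e_Q=e(x_Q,4r_Q).
\]
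If $\theta(\Omega)=0$, then $(\theta_j)_{j\ge1}$ denotes the nonincreasing rearrangement of $(\theta_Q)_{Q\in\D}$.
\end{defn}

Write $Q\sim Q'$ if $1/8\le r_Q/r_{Q'}\le8$ and the balls $\frac34B_Q$, $\frac34B_{Q'}$ share a point of $\Sigma$. Each $Q$ has at most $C$ such neighbors, and by \eqref{nested},
\begin{equation}\label{neighbors}
|e_Q-e_{Q'}|\le C(\theta_Q+\theta_{Q'})\qquad(Q\sim Q').
\end{equation}

The blow-ups will give flatness in measure, and the next lemma converts this into flatness of $\Sigma$. Let $\F$ consist of all half-spaces, together with $\emptyset$ and $\R^n$. Put
\[
\alpha(x,r)=\min_{H\in\F}\frac{|(\Omega\triangle H)\cap B(x,r)|}{|B(x,r)|},
\]
and let $\alpha_0(x,r)$ be the same minimum over half-spaces with $x\in\partial H$.

\begin{lemma}\label{l:volume}
There is $\eta=\eta(n)>0$ such that $\Omega$ is flat below $r_0/2$ if either
\begin{enumerate}
\item[(a)] $\alpha(x,r)\le\eta$ for all $x\in\R^n$ and $r\le r_0$, or
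\item[(b)] $\alpha_0(x,r)\le\eta$ for all $x\in\Sigma$ and $r\le r_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $3c_0$ be the fraction of the unit ball that lies in $\{y_n>1/2\}$, and let $\eta<2^{-n}c_0$. We claim that
\begin{equation}\label{density}
\min\{|B\cap\Omega|,|B\setminus\Omega|\}\ge c_0|B|\qquad\text{for }B=B(x,r),\ x\in\Sigma,\ r\le r_0 .
\end{equation}
This is clear in case (b). In case (a), suppose that $|B\setminus\Omega|<c_0|B|$. The optimal $H$ satisfies $|B\setminus H|<2c_0|B|$, so it contains $\frac12B$. Therefore $|\frac12B\setminus\Omega|\le\eta|B|<c_0|\frac12B|$. We may iterate, and we may do the same at all centers close to $x$. Lebesgue's density theorem then gives $x\in\Omega^+$, a contradiction. The other bound is symmetric.

Now let $x\in\Sigma$ and $r\le r_0/2$. By \eqref{density}, the optimal $H$ for $B(x,2r)$ is a half-space. For $y\in\Sigma\cap B(x,r)$ put $s=\min\{r,\dist(y,\partial H)\}$. Then \eqref{density} gives $c_0s^n\le\eta(2r)^n$. So $\Sigma\cap B(x,r)$, including $x$, lies within $C\eta^{1/n}r$ of $\partial H$. Each of the two remaining caps lies in one phase, and for small $\eta$ it is the phase prescribed by $H$. Hence $\theta(x,r)\le C\eta^{1/n}\le\eta_0$.
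\end{proof}

The following two lemmas turn averaged bounds on the height of $\Sigma$ into bounds on $\theta$, with no loss of powers.

\begin{lemma}\label{l:rec}
Let $\Omega$ be flat below $r_0$. Let $x\in\Sigma$, $r\le r_0$, $0<\tau\le1/4$ and $\kappa=\tau/(4n)$. Suppose that $L$ is a hyperplane such that
\[
\dist(\Sigma\cap B(z,\kappa r),L)\le tr\qquad\text{for every }z\in\Sigma\cap B(x,2r).
\]
Then
\[
\theta(x,r)\le2t+2\tau\sup_{y\in\Sigma\cap B(x,r)}\theta(y,\tau r).
\]
\end{lemma}

\begin{proof}
We may assume that the inequality in the hypothesis is strict. Fix $y\in\Sigma\cap B(x,r)$, and choose coordinates in which $y=0$ and $e(y,\tau r)$ is vertical. Consider the $2(n-1)$ points on the horizontal axes at distance $\tau r/2$ from $0$. The vertical line through each of them meets both phases, and it meets $\Sigma$ at height at most $\eta_0\tau r$. Move each of these points of $\Sigma$ by less than $\kappa r$ to a point of $\Sigma$ within $tr$ of $L$.

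The new points lie in $B(y,\tau r)$, so their heights are at most $\tau r\,\theta(y,\tau r)$. The convex hull of their horizontal projections contains $0$, because $\kappa<\tau/(2\sqrt{n-1})$. Thus $\dist(y,L)\le(t+\tau\theta(y,\tau r))r$.

This holds for $y=x$ too. So, if $t'$ is the right side of the asserted inequality, $\Sigma\cap B(x,r)$ lies within $t'r$ of a hyperplane through $x$. We may assume $t'<\eta_0$. The two remaining caps then lie in different phases, since each phase fills almost half of $B(x,r)$. Hence $\theta(x,r)\le t'$.
\end{proof}

\begin{lemma}\label{l:sum}
There is $\tau=\tau(n)\le1/4$ with the following property. Suppose that $\theta(\Omega)=0$ and that, for all but finitely many $Q$, numbers $a_Q\ge0$ satisfy
\[
\theta_Q\le a_Q+2\tau\sup_{y\in\Sigma\cap B_Q}\theta(y,4\tau r_Q).
\]
Then for $s\in\{1,2\}$ and all $m$,
\[
\sum_{j\le m}\theta_j^s\le C\sup_{\#\mathcal A\le m}\sum_{Q\in\mathcal A}a_Q^s+C_\Omega .
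\]
\end{lemma}

\begin{proof}
Let $\tau$ be a power of $2$, and discard the finitely many generations up to the last one containing an exception. For $y\in\Sigma\cap B_Q$, the ball $B(y,4\tau r_Q)$ lies in some $B_{Q'}$ with $r_{Q'}=2\tau r_Q$ and $|x_Q-x_{Q'}|\le5r_Q$. By \eqref{nested}, $\theta_Q\le a_Q+8\tau\theta_{Q'}$ for one such $Q'$. The map $Q\mapsto Q'$ has multiplicity at most $C(n)$, independently of $\tau$.

Let $\Theta$ be the supremum of the $\ell^s$ norm of $(\theta_Q)$ over families of at most $m$ remaining indices, and define $A$ in the same way for $(a_Q)$. Then $\Theta\le A+C\tau\Theta$ and $\Theta\le m$. For small $\tau$ we get $\Theta\le2A$.
\end{proof}

Finally, given $R\ge1$, let $\rho(z)$ be $|z|^n$ times a smooth cutoff equal to $1$ on $B(0,2R)$. A dyadic decomposition at the origin shows that
\begin{equation}\label{rho}
\rho(z)=\int\widehat\rho(\zeta)e^{i\zeta\cdot z}\,d\zeta,\qquad|\widehat\rho(\zeta)|\le C_R\langle\zeta\rangle^{-2n},\qquad\langle\zeta\rangle=1+|\zeta| .
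\end{equation}

\section{Pseudo blow-ups and flatness of the boundary}

In this section we show that a small essential norm, in either setting, makes $\Omega$ flat below some scale. We begin with $L^p$, and write $p'=p/(p-1)$.

\begin{lemma}\label{l:tilt}
There is $\eta_1=\eta_1(n)\in(0,1/4)$ with the following property. Suppose that $\|K\|_\ess<\delta$. Then there is $r_0>0$ such that, whenever $x\in\Sigma$, $r\le r_0$ and $\alpha_0(x,r)\le\eta_1$, some hyperplane $L$ meeting $B(x,r)$, with unit normal $e$, satisfies $|e-e(x,r)|\le C\theta(x,r)$ and
\begin{equation}\label{tilt}
\int_{B(x,r)}\Big(|\nu(y)\wedge e|+\frac{\dist(y,L)}r\Big)^{p'}d\sigma(y)\le C\delta^{p'}r^{n-1}.
\end{equation}
\end{lemma}

The right side of \eqref{tilt} does not involve $\sigma(B(x,r))$, for which we have no upper bound yet.

\begin{proof}
Compact subsets of $L^p(\sigma)$ are uniformly $p$-integrable, and $\sigma$ is finite with no atoms. So $\|\chi_BK\chi_B\|\le\delta$ for all balls of radius at most some $r_0$. This bound and the conclusion are invariant under translations and dilations, so let $B=B(0,1)$.

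Let $f,g$ be bounded, with disjoint compact supports in $B$. Pair $K(e^{-i\zeta\cdot}f)$ with $e^{i\zeta\cdot}g$ and integrate against $\widehat\rho$, with $R=1$. This multiplies the kernel by $|z-y|^n$ and gives
\begin{equation}\label{bilinear}
\Big|\iint\nu(y)\cdot(y-z)\,f(y)g(z)\,d\sigma(y)\,d\sigma(z)\Big|\le C\delta\|f\|_p\|g\|_{p'} .
\end{equation}
The new kernel is bounded. By inner regularity, \eqref{bilinear} holds whenever $fg=0$.

To remove this restriction, divide $B$ by a fine dyadic grid. Let $A$ be a random union of cells, each chosen independently with probability $1/2$. Apply \eqref{bilinear} to $f\chi_A$ and $g\chi_{B\setminus A}$. The expected value of the integral is one quarter of the integral over pairs $(y,z)$ in different cells. Since the diagonal is $\sigma\times\sigma$-null, refining the grid proves \eqref{bilinear} for all bounded $f,g$ on $B$.

Let $H$ attain $\alpha_0(0,1)$. Take a regular simplex in $\partial H$ whose $n$ vertices are at distance $1/2$ from $0$. Let $B_1,\dots,B_n$ be balls of small radius $c(n)$ about the vertices. If $\eta_1$ is small, then $\Omega$ and its complement each fill at least a quarter of $B_i$, so $\sigma(B_i)\ge c$. Let $z_i\in B_i$ be the barycenter of $\sigma$ on $B_i$. Taking $g=\chi_{B_i}/\sigma(B_i)$ in \eqref{bilinear} gives
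\begin{equation}\label{bary}
\int_B|\nu(y)\cdot(y-z_i)|^{p'}d\sigma(y)\le C\delta^{p'} .
\end{equation}

The $z_i$ form a uniformly nondegenerate simplex. Let $L$ be their affine span. They lie in the slab $|z\cdot e(0,1)|\le\theta(0,1)$, so one of the normals $e$ of $L$ is within $C\theta(0,1)$ of $e(0,1)$. For $y\in B$ put $t=\max_i|\nu(y)\cdot(y-z_i)|$. Then $|\nu(y)\cdot(z_i-z_1)|\le2t$ for all $i$, so $|\nu(y)\wedge e|\le Ct$. Thus $\nu(y)$ is within $Ct$ of $\pm e$, and $\dist(y,L)=|e\cdot(y-z_1)|\le Ct$. Now \eqref{tilt} follows from \eqref{bary}.
\end{proof}

\begin{prop}\label{p:flatK}
There is $\varepsilon_0=\varepsilon_0(n,p)>0$ such that if $\|K\|_\ess<\varepsilon_0$, then $\Omega$ is flat below some scale.
\end{prop}

\begin{proof}
Take $\eta\le\eta_1$ as in Lemma \ref{l:volume}. By continuity it suffices to show that $\alpha_0(x,r)<\eta$ for $x\in\partial^*\Omega$ and $r\le r_0$, with $r_0$ from Lemma \ref{l:tilt}. For such $x$, De Giorgi's theorem gives $\alpha_0(x,r)\to0$ as $r\to0$. If the bound fails, there is therefore a least radius at which $\alpha_0(x,r)=\eta$.

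Suppose that this happens for a sequence of sets with $\delta_j\to0$. Rescale each of these balls to $B=B(0,1)$. We obtain sets $\Omega_j$ with
\begin{equation}\label{firstbad}
\alpha_0(0,1)=\eta,\qquad\alpha_0(0,1/2)\le\eta ,
\end{equation}
and hyperplanes $L_j$ as in \eqref{tilt}. Along a subsequence $L_j\to L$, and the perimeter of $\Omega_j$ tends to zero on compact subsets of $B\setminus L$. By compactness in BV, a further subsequence converges in $L^1(B)$ to a set whose indicator is locally constant in $B\setminus L$.

The limit satisfies \eqref{firstbad}. So it is neither empty nor full, and it agrees in $B$ with a half-space $H$. For a half-space,
\[
\alpha_0(0,s)=\Big|\frac{|H\cap B(0,s)|}{|B(0,s)|}-\frac12\Big| .
\]
This is a strictly increasing function of $\dist(0,\partial H)/s$ until it reaches $1/2$. Since $0<\eta<1/2$, we get $\alpha_0(0,1/2)>\eta$, which contradicts \eqref{firstbad}.
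\end{proof}

We turn to the energy space, with $n\ge3$. Let $S=2\chi_\Omega-1$, and let $P$ be the orthogonal projection onto $\E$. Then $PT=NP$. The norm $\|Pu\|$ is the distance from $u$ to $Z^+\oplus Z^-$, and it plays the role of a trace norm. For $f\in C_c^\infty$ we have $\Delta Tf=\operatorname{div}(S\nabla f)$, so
\begin{equation}\label{Tf}
Tf(x)=\frac1\omega\int S(y)\,\nabla f(y)\cdot\frac{x-y}{|x-y|^n}\,dy .
\end{equation}
The unitary map $f\mapsto r^{1-n/2}f((\cdot-x)/r)$ intertwines the operators of $(\Omega-x)/r$ with those of $\Omega$.

\begin{lemma}\label{l:affine}
For $f,g\in C_c^\infty(B(0,R))$, the affine function
\[
\ell_f(x)=\int S(y)\big(\nabla f(y)\cdot(x-y)-nf(y)\big)\,dy
\]
satisfies
\[
\|P(g\ell_f)\|\le C_{g,R}\int\langle\zeta\rangle^{1-2n}\|NP(e^{-i\zeta\cdot}f)\|\,d\zeta .
\]
\end{lemma}

\begin{proof}
For $x\in B(0,R)$, formulas \eqref{rho} and \eqref{Tf} give
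\[
\omega\int\widehat\rho(\zeta)e^{i\zeta\cdot x}\,T(e^{-i\zeta\cdot}f)(x)\,d\zeta
=\int S(y)\,\nabla_y\big(|x-y|^nf(y)\big)\cdot\frac{x-y}{|x-y|^n}\,dy=\ell_f(x).
\]
By Sobolev's inequality, multiplication by $ge^{i\zeta\cdot}$ has norm at most $C_g\langle\zeta\rangle$ on $\dot H^1$. It preserves $Z^\pm$, so $\|P(ge^{i\zeta\cdot}u)\|\le C_g\langle\zeta\rangle\|Pu\|$. After multiplication by $g$ the integral above converges in $\dot H^1$, because $\langle\zeta\rangle^{2-2n}$ is integrable for $n\ge3$. Apply $P$ and use $PT=NP$.
\end{proof}

We can now classify the limits of pseudo blow-ups.

\begin{theorem}\label{t:limit}
Let $\Omega_j$ be bounded measurable sets, with associated $S_j,T_j,P_j,N_j$. Suppose that $\|N_jP_jf\|\to0$ for every $f\in C_c^\infty$, and that $S_j\to s$ weak-$*$ in $L^\infty$. Then either $s=0$, or $s=2\chi_H-1$ with $H\in\F$.
\end{theorem}

\begin{proof}
We first show that if $v_j\rightharpoonup v$ in $\dot H^1$ and $\|P_jv_j\|\to0$, then
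\begin{equation}\label{limit}
(1-s^2)v=0\quad\text{and}\quad sv\in\dot H^1 .
\end{equation}
Write $v_j=v_j^++v_j^-+P_jv_j$ with $v_j^\pm\in Z_j^\pm$. Along a subsequence, $v_j^\pm$ converges to some $v^\pm$, weakly in $\dot H^1$ and strongly in $L^2_{loc}$. Since $(1\mp S_j)v_j^\pm=0$, we get $sv^\pm=\pm v^\pm$. As $v=v^++v^-$, this proves \eqref{limit}.

If $s$ is constant, then $T_jf\rightharpoonup sf$ and $\|P_jT_jf\|\to0$. By \eqref{limit}, $s(1-s^2)=0$.

If $s$ is not constant, choose a real $f$ with $\int s\nabla f\ne0$. The functions $\ell_f$ associated with $\Omega_j$ converge to a nonconstant affine function $\ell$. By Lemma \ref{l:affine} and dominated convergence, \eqref{limit} holds with $v=g\ell$ for every $g\in C_c^\infty$. Hence $|s|=1$ a.e., and $s\in H^1_{loc}(\{\ell\ne0\})$. So $s$ is constant on each side of the hyperplane $\{\ell=0\}$.
\end{proof}

Unit vectors in $\dot H^1$ whose supports have measure tending to zero converge weakly to zero. Therefore
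\begin{equation}\label{local}
\limsup_{r\to0}\ \sup\big\{\|NPf\|:\ x\in\R^n,\ f\in C_c^\infty(B(x,r)),\ \|f\|\le1\big\}\le\|N\|_\ess .
\end{equation}

\begin{prop}\label{p:flatN}
There is $\varepsilon_0=\varepsilon_0(n)>0$ such that if $\|N\|_\ess<\varepsilon_0$, then $\Omega$ is flat below some scale.
\end{prop}

\begin{proof}
Fix a metric for the weak-$*$ topology on the unit ball of $L^\infty$. The set $\F'=\{2\chi_H-1:H\in\F\}$ is compact and does not contain $0$. Weak-$*$ convergence of functions $S_j$ to $s\in\F'$ implies convergence in $L^1_{loc}$, because $|S_j-s|=1-sS_j$. We can therefore choose $\gamma>0$ with two properties. The open $\gamma$-neighborhoods of $\F'$ and of $0$ are disjoint. Every set whose function $S$ lies in the first neighborhood has $\alpha(0,1)\le\eta$, with $\eta$ from Lemma \ref{l:volume}.

We claim that if $\varepsilon_0$ is small, then for some $r_0$ all the functions $S(x+r\,\cdot)$, with $x\in\R^n$ and $r\le r_0$, lie in the union of these two neighborhoods. If not, there is a sequence of sets with essential norms less than $1/j$, each having exceptional pairs $(x,r)$ with $r$ arbitrarily small. By \eqref{local}, we can choose an exceptional pair so that the rescaled set satisfies $\|N_jP_jf\|\le\|f\|/j$ for $f\in C_c^\infty(B(0,j))$. A weak-$*$ limit point of the $S_j$ then contradicts Theorem \ref{t:limit}.

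The map $(x,r)\mapsto S(x+r\,\cdot)$ is continuous on the connected set $\R^n\times(0,r_0]$, and it tends to $-1\in\F'$ as $|x|\to\infty$. So its image lies entirely in the neighborhood of $\F'$. Lemma \ref{l:volume}(a) completes the proof.
\end{proof}

\section{Analytic estimates on flat domains}

With flatness available, we now prove estimates that are linear in the size of the operator.

\begin{prop}\label{p:normal}
Suppose that $\Omega$ is flat below some scale and that $\|K\|_\ess<\delta$, where $\delta$ is small in terms of $n$ and $p$. Then for all small $r$, uniformly in $x\in\Sigma$, there is a unit vector $e$ such that
\[
\int_{B(x,r)}|\nu-e|^{p'}d\sigma\le C\delta^{p'}r^{n-1},\qquad\sigma(B(x,r))\le Cr^{n-1}.
\]
\end{prop}

\begin{proof}
Since $\alpha_0\le C\eta_0\le\eta_1$, Lemma \ref{l:tilt} applies to all small balls centered on $\Sigma$. Let $e$ be the vector it gives for $B(x,2r)$, and let $B=B(x,r)$. Estimate \eqref{tilt} controls $\nu$ only up to sign, so we must exclude sheets with the opposite orientation. Put
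\[
G=\Big\{y\in B\cap\partial^*\Omega:\ \fint_{B(y,s)}|\nu\wedge e|\,d\sigma\le\tfrac1{100}\ \text{ for all }s\le r\Big\}.
\]
The centered maximal inequality holds for every Radon measure. Together with \eqref{tilt} it gives $\sigma(B\setminus G)\le C\delta^{p'}r^{n-1}$.

Let $y\in G$ and $s\le r$, and let $e'$ be the vector of Lemma \ref{l:tilt} for $B(y,s)$. By \eqref{tilt} and \eqref{lowerAR}, the mean of $|\nu\wedge e'|$ on $B(y,s)$ is at most $C\delta$. Hence
\[
|e\wedge e(y,s)|\le\tfrac1{100}+C\delta+C\eta_0\le\tfrac1{10}.
\]
By \eqref{nested}, $|e(y,r)-e|\le C\eta_0$ and $|e(y,s/2)-e(y,s)|\le8\eta_0$. By induction, $e\cdot e(y,2^{-i}r)>0.99$ for all $i$. The blow-up of $\Omega$ at $y$ is the half-space with outer normal $\nu(y)$, so $\limsup_{s\to0}|e(y,s)-\nu(y)|\le2\eta_0$. Thus $\nu\cdot e>0$ on $G$.

It follows that $|\nu-e|\le\sqrt2\,|\nu\wedge e|$ on $G$. With \eqref{tilt} and the bound on $\sigma(B\setminus G)$, this proves the first estimate. For the second, integrate the inequality $1\le2\nu\cdot e+3|\nu-e|^{p'}$ over $B$, and use the Gauss--Green bound $|\int_B\nu\,d\sigma|\le\omega r^{n-1}$.
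\end{proof}

For the rest of the section $n\ge3$. Fix a nonzero radial $f\in C_c^\infty(B(0,1))$ with $f\ge0$, and put
\[
f_{\zeta,x,r}(y)=r^{1-n/2}e^{-i\zeta\cdot(y-x)/r}f\Big(\frac{y-x}r\Big),\qquad
a(x,r)=\int\langle\zeta\rangle^{1-2n}\|NPf_{\zeta,x,r}\|\,d\zeta .
\]

\begin{prop}\label{p:lower}
Let $\Omega$ be flat below $r_0$. For $x\in\Sigma$, $r\le r_0$ and $0<\tau\le1/4$,
\[
\theta(x,r)\le C_\tau a(x,r)+2\tau\sup_{y\in\Sigma\cap B(x,r)}\theta(y,\tau r).
\]
\end{prop}

\begin{proof}
Rescale so that $x=0$ and $r=1$, and let $\ell=\ell_f$. For a half-space through $0$, the length of $\int S\nabla f$ is twice the integral of $f$ over a hyperplane through $0$. Since $\eta_0$ is small, it follows that $|\nabla\ell|\ge c$. Fix $g\in C_c^\infty(B(0,4))$ equal to $1$ on $B(0,3)$. By Lemma \ref{l:affine},
\[
g\ell=u^++u^-+v,\qquad u^\pm\in Z^\pm,\qquad\|v\|\le Ca(0,1).
\]

Let $B=B(z,\kappa)$, where $z\in\Sigma\cap B(0,2)$ and $\kappa=\tau/(4n)$. Put $t=\inf_{\Sigma\cap B}|\ell|$. By Lemma \ref{l:rec} with $L=\{\ell=0\}$, it suffices to prove that $t\le C_\tau\|v\|$.

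The function $(t-|\ell|)_+$ vanishes on $\Sigma\cap B$, so $h=\chi_{\Omega^+}(t-|\ell|)_+$ is Lipschitz in $B$. Put $w=(t-|v|)_+$. Almost everywhere in $B\cap\Omega$ we have $\ell=u^++v$, and hence $w\le h+|u^+|$. Almost everywhere in $B\setminus\Omega$ we have $h+|u^+|=0$. Therefore
\[
\chi_\Omega w=\min\{w,\ h+|u^+|\}\in H^1(B).
\]
The gradient of this function is $\chi_\Omega\nabla w$, and the function vanishes on almost half of $B$. The Poincar\'e and Sobolev inequalities give
\[
t\,|B\cap\Omega|^{1/2}\le\|\chi_\Omega w\|_{L^2(B)}+\|v\|_{L^2(B)}\le C\|v\| .
\]
Since $|B\cap\Omega|\ge c\kappa^n$, this is the required bound.
\end{proof}

For the opposite estimate, write $d(y)=\dist(y,\Sigma)$ and
\[
\mu_Q=\sum_{Q'\sim Q}\theta_{Q'},\qquad V_Q=\big\{y\in B(x_Q,\tfrac52r_Q):\ r_Q/800<d(y)<r_Q/50\big\}.
\]
The sets $V_Q$ have bounded overlap. Functions in $\E$ are harmonic off $\Sigma$, since $C_c^\infty(\Omega^\pm)\subset Z^\pm$.

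\begin{prop}\label{p:upper}
Let $\Omega$ be flat below $r_0$. There is a compact set $X$, disjoint from $\Sigma$, such that
\begin{equation}\label{upper}
|\langle Nu,u\rangle|\le C\sum_Q\mu_Q\int_{V_Q}|\nabla u|^2+C_\Omega\int_X|u|^2\qquad(u\in\E).
\end{equation}
\end{prop}

\begin{proof}
We construct a reflection across $\Sigma$. Let $b=10^{-5}r_0$ and
\[
U_Q=\{y\in B(x_Q,2r_Q):\ r_Q/400<d(y)<r_Q/100\}.
\]
Slightly smaller sets of the same form still cover $\{0<d<b\}$. So on that region there is a smooth partition of unity $\psi_Q$, subordinate to the $U_Q$, with $|\nabla\psi_Q|\le C/r_Q$. Let $\Phi_Q$ be the reflection in the hyperplane $L_Q$ through $x_Q$ normal to $e_Q$, and put $\Phi=\sum\psi_Q\Phi_Q$.

If $U_{Q'}$ meets $V_Q$, then $Q'\sim Q$. In that case \eqref{neighbors} holds, and $L_Q$ and $L_{Q'}$ both pass within $C\mu_Qr_Q$ of a common point of $B_Q$. Hence
\begin{equation}\label{Phi}
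r_Q^{-1}|\Phi-\Phi_Q|+|D\Phi-D\Phi_Q|\le C\mu_Q\le C\eta_0\qquad\text{on }V_Q\cap\{d<b\}.
\end{equation}
Let $y\in U_Q$ with $d(y)<b/2$. In $B(y,r_Q/10)$, the functions $d$ and $\dist(\cdot,L_Q)$ differ by at most $4\theta_Qr_Q$. So $\Phi(y)$ lies in the phase opposite to that of $y$, and
\[
\tfrac34d(y)\le d(\Phi(y))\le\tfrac43d(y),\qquad|\Phi(y)-y|\le3d(y),\qquad\Phi(y)\in V_Q .
\]

The map $\Phi$ is injective on $\{0<d<b/2\}$. Indeed, if $\Phi(y')=\Phi(y)$, these bounds give $y'\in V_Q$. Then \eqref{Phi} gives
\[
|y-y'|=|\Phi_Q(y)-\Phi_Q(y')|\le C\eta_0r_Q<d(y)/2 .
\]
On the ball $B(y,d(y)/2)\subset V_Q$, the derivative $D\Phi$ is close to a fixed isometry. Hence $y'=y$.

Let $\varphi$ be a Lipschitz cutoff equal to $1$ on $\{d\le b/4\}$ and to $0$ on $\{d\ge b/2\}$. For $u\in C_c^\infty(\R^n)$ put
\[
Eu=\chi_{\Omega^-}\,\varphi\,(u\circ\Phi-u).
\]
This function is $O(d)$ and has bounded gradient off $\Sigma$, so it is Lipschitz and belongs to $Z^-$. A change of variables gives $\|Eu\|\le C_\Omega\|u\|$. By density, the same formula defines a bounded map $E:\dot H^1\to Z^-$.

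If $u\in\E$, then $u\perp Eu$. We use this, together with \eqref{Phi} and the injectivity of $\Phi$, to obtain
\begin{align*}
\int_{\Omega^-}|\nabla u|^2&\le\int_{\Omega^-}|\nabla(u+Eu)|^2\\
&\le\int_{\Omega^+}|\nabla u|^2+C\sum_Q\mu_Q\int_{V_Q}|\nabla u|^2+C\int_{\{d\ge b/8\}}|\nabla u|^2+C_\Omega\int_X|u|^2,
\end{align*}
where $X=\{b/16\le d\le b\}$. Let $\psi$ be a Lipschitz function equal to $0$ on $\{d\le b/16\}$ and to $1$ on $\{d\ge b/8\}$. Then $\psi^2u\in Z^+\oplus Z^-$ is orthogonal to $u$. Caccioppoli's argument therefore bounds the third term by $C_\Omega\int_X|u|^2$. Exchanging the two phases completes the proof.
\end{proof}

\section{Proof of Theorems \ref{t:Lp}, \ref{t:energy} and \ref{t:schatten}}

\begin{proof}[Proof of Theorem \ref{t:Lp}]
Let $\|K\|_\ess<\delta<\varepsilon_0$. By Proposition \ref{p:flatK}, $\Omega$ is flat below some scale. By Proposition \ref{p:normal} and \eqref{lowerAR}, $\sigma$ is Ahlfors regular and $\osc(\nu)\le C\delta$.

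Apply \eqref{tilt} to $B(x,3r)$. By \eqref{lowerAR}, the resulting hyperplane satisfies the hypothesis of Lemma \ref{l:rec} with $\tau=1/4$ and $t=C\delta$. Thus $\theta(\Omega)\le C\delta+\frac12\theta(\Omega)$. Letting $\delta$ decrease to $\|K\|_\ess$ proves the estimate, and with it the ``only if'' part. The ``if'' part is Theorem \ref{t:known}(a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:energy}]
Under either smallness assumption, $\Omega$ is flat below some scale. This follows from Proposition \ref{p:flatN} or from the definition. By \eqref{local} and the bound $\|f_{\zeta,x,r}\|\le C\langle\zeta\rangle$,
\[
\limsup_{r\to0}\sup_xa(x,r)\le C\|N\|_\ess .
\]
Proposition \ref{p:lower} with $\tau=1/4$ now gives $\theta(\Omega)\le C\|N\|_\ess$.

Conversely, let $u_j\in\E$ be unit vectors that tend weakly to zero. They are harmonic off $\Sigma$, so they and their gradients tend to zero locally uniformly there. By \eqref{upper} and the bounded overlap of the $V_Q$, we get $\limsup|\langle Nu_j,u_j\rangle|\le C\theta(\Omega)$. Since $N$ is self-adjoint, $\|N\|_\ess\le C\theta(\Omega)$. The statement about compactness is the case in which one of the two quantities is zero.
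\end{proof}

\begin{proof}[Proof of Theorem \ref{t:schatten}]
By Theorem \ref{t:energy}, $\theta(\Omega)=0$. We prove that for all $m$,
\begin{align}
\sum_{j\le m}|\lambda_j|&\le C\sum_{j\le m}\theta_j+C_\Omega,\label{KF1}\\
\sum_{j\le m}\theta_j^2&\le C\sum_{j\le m}\lambda_j^2+C_\Omega .\label{KF2}
\end{align}
After $C_\Omega$ is absorbed into the first term, these are weak majorizations. The Hardy--Littlewood--P\'olya inequality for the increasing convex functions $t^q$ and $t^{q/2}$ then gives \eqref{compare}.

Let $u_1,\dots,u_m$ be orthonormal eigenvectors for $\lambda_1,\dots,\lambda_m$. For $u\in\E$, the mean value property gives $|\nabla u(y)|^2\le Cd(y)^{-n}\|u\|^2$, and $|u|\le C_\Omega\|u\|$ on $X$. By Bessel's inequality, $\sum_j\int_X|u_j|^2\le C_\Omega$, and the numbers
\[
w_Q=\sum_{Q'\sim Q}\sum_{j\le m}\int_{V_{Q'}}|\nabla u_j|^2
\]
are at most $C$. By bounded overlap, $\sum_Qw_Q\le Cm$. Hence $\sum_Q\theta_Qw_Q\le C\sum_{j\le m}\theta_j$. Summing \eqref{upper} over the $u_j$ proves \eqref{KF1}.

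For \eqref{KF2}, write $f_{\zeta,Q}=f_{\zeta,x_Q,4r_Q}$. Given finitely many coefficients $c_Q$, put
\[
F_k=\sum_{Q\in\D_k}c_Qf_{\zeta,Q},\qquad s_k^2=\sum_{Q\in\D_k}|c_Q|^2 .
\]
The supports in one generation have bounded overlap. So $\|F_k\|_{L^2}\le C2^{-k}s_k$ and $\|\Delta F_k\|_{L^2}\le C\langle\zeta\rangle^22^ks_k$. Integration by parts gives $|\langle F_k,F_l\rangle|\le C\langle\zeta\rangle^22^{-|k-l|}s_ks_l$. Thus the map $(c_Q)\mapsto\sum c_Qf_{\zeta,Q}$ from $\ell^2$ to $\dot H^1$ has norm at most $C\langle\zeta\rangle$.

Restrict this map to a family $\mathcal A$ of at most $m$ indices, and compose it with $NP$. The composition has rank at most $m$, and its $j$th singular value is at most $C\langle\zeta\rangle|\lambda_j|$. Computing its Hilbert--Schmidt norm, we find
\[
\sum_{Q\in\mathcal A}\|NPf_{\zeta,Q}\|^2\le C\langle\zeta\rangle^2\sum_{j\le m}\lambda_j^2 .
\]
By Minkowski's inequality, $\sum_{Q\in\mathcal A}a(x_Q,4r_Q)^2\le C\sum_{j\le m}\lambda_j^2$. Proposition \ref{p:lower} and Lemma \ref{l:sum} give \eqref{KF2}.

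It remains to prove \eqref{universal}. Let $e$ be a unit vector, and let $y$ maximize $y\cdot e$ on $\Sigma$. The half-space $\{z:(z-y)\cdot e>0\}$ misses $\Sigma$ and is unbounded, so it lies in $\Omega^-$. Given $k$, choose $Q\in\D_k$ with $|y-x_Q|<r_Q$. Then
\[
\{z\in B(y,r_Q):(z-y)\cdot e_Q<-8\theta_Qr_Q\}\subset\Omega^+ .
\]
Since the phases are disjoint, $|e-e_Q|\le16\theta_Q$. So the spherical caps with centers $e_Q$ and radii $16\theta_Q$, for $Q\in\D_k$, cover the unit sphere. Consequently
\[
\sum_{Q\in\D_k}\theta_Q^{n-1}\ge c\qquad\text{for every }k .
\]
The first $k$ generations contain at most $C_\Omega2^{nk}$ indices. By \eqref{compare} with $q=n-1$, we obtain $\sum_{j\le m}|\lambda_j|^{n-1}\ge c\log m-C_\Omega$. This implies \eqref{universal}.
\end{proof}

\section{Critical case: reduction to chord-arc domains}

A vanishing Reifenberg flat domain may have infinite perimeter. We first show that this cannot happen when $N$ is in a Schatten class. Theorem \ref{t:critical} then follows from the Poincar\'e inequality on the boundary.

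\begin{prop}\label{p:ca}
If $\sum_Q\theta_Q^q<\infty$ for some $q\in(1,\infty)$, then $\Omega$ has finite perimeter and is a vanishing chord-arc domain.
\end{prop}

\begin{proof}
By \eqref{nested}, $\theta(\Omega)=0$. If $\theta(x,r)\le\tau$, then $\Sigma\cap B(x,r)$ is covered by $C(n)\tau^{1-n}$ balls of radius $\tau r$ centered on $\Sigma$. Iterate this with a small $\tau=\tau(n,q)$. For large $l$ and $R\in\D_l$, we find that at most $C2^{i(n-1)(1+1/q)}$ indices $Q\in\D_{l+i}$ have $x_Q\in B_R$. Since $(1+1/q)(1-1/q)<1$, H\"older's inequality in each generation gives
\begin{equation}\label{carleson}
\sum_{r_Q\le r_R,\ x_Q\in B_R}\theta_Qr_Q^{n-1}\le\gamma_l\,r_R^{n-1},\qquad\gamma_l=C\Big(\sum_{r_Q\le2^{-l}}\theta_Q^q\Big)^{1/q}\longrightarrow0 .
\end{equation}

Fix a large $l_0$ and let $k\ge l_0$. Let $\phi_k$ be a standard mollifier supported in $B(0,2^{-k})$. The field $W=-\nabla(\chi_\Omega*\phi_k)$ vanishes where $d\ge2^{-k}$. Put
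\[
M=\max\Big\{r_R^{1-n}\int_{\frac12B_R}|W|:\ R\in\D_l,\ l_0\le l\le k\Big\}<\infty .
\]

Take such an $R$, and a point $y\in\frac12B_R$ with $d(y)<2^{-k}$. For $l\le i\le k$, choose $Q_i\in\D_i$ with $y\in\frac12B_{Q_i}$ and $Q_l=R$. Then $Q_i\sim Q_{i+1}$. Comparison with a half-space shows that $W(y)$ is within $C2^k\theta_{Q_k}$ of a nonnegative multiple of $e_{Q_k}$. By \eqref{neighbors},
\[
\big|W(y)-|W(y)|e_R\big|\le C2^k\theta_{Q_k}+C|W(y)|\sum_{i=l}^k\theta_{Q_i}.
\]
Integrating and using \eqref{carleson}, we get
\begin{equation}\label{excess}
\int_{\frac12B_R}\big(|W|-W\cdot e_R\big)\le C(1+M)\gamma_l\,r_R^{n-1}.
\end{equation}
The divergence theorem bounds $\int_{\frac12B_R}W\cdot e_R$ by $Cr_R^{n-1}$. Thus $M\le C+C(1+M)\gamma_{l_0}$. If $l_0$ is large, then $M\le C$ independently of $k$.

Let $k\to\infty$. We conclude that $\Omega$ has finite perimeter and that $W\,dy\rightharpoonup\nu\,d\sigma$. By lower semicontinuity and \eqref{excess},
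\[
\sigma(\tfrac12B_R)\le Cr_R^{n-1},\qquad\int_{\frac12B_R}(1-\nu\cdot e_R)\,d\sigma\le C\gamma_l\,r_R^{n-1}.
\]
Together with \eqref{lowerAR}, these show that $\sigma$ is Ahlfors regular and that $\osc(\nu)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:critical}]
In this proof constants may depend on $\Omega$. We write $\mathcal M$ for the maximal operator of $\sigma$, which is bounded on $L^{n-1}(\sigma)$ because $n\ge3$.

Assume (i). By \eqref{compare} with $q=n$ and Proposition \ref{p:ca}, $\Omega$ is a vanishing chord-arc domain. By \eqref{compare} with $q=n-1$, the sum of $\theta_Q^{n-1}$ over the first $k$ generations is $O(k)$. Hence $\sum_{Q\in\D_k}\theta_Q^{n-1}\le C$ for infinitely many $k$.

For these $k$, let $\psi_Q$ be a partition of unity on $\Sigma$ subordinate to the balls $\frac12B_Q$, $Q\in\D_k$, with Lipschitz constants at most $C2^k$. Put $\nu_k=\sum\psi_Qe_Q$. Since $\theta(\Omega)=0$, we have $\nu_k\to\nu$ on $\partial^*\Omega$. By \eqref{neighbors},
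\[
\Lip\nu_k\le g_k:=C2^k\sum_{Q\in\D_k}\theta_Q\chi_{B_Q},\qquad\int g_k^{n-1}d\sigma\le C\sum_{Q\in\D_k}\theta_Q^{n-1}\le C .
\]
Theorem \ref{t:known}(b) and a telescoping sum over dyadic balls give
\[
|\nu_k(x)-\nu_k(y)|\le C|x-y|\big(1+\mathcal Mg_k(x)+\mathcal Mg_k(y)\big).
\]
Passing to a weak limit of $\mathcal Mg_k$ in $L^{n-1}(\sigma)$ proves (ii).

Assume (ii). Then $N$ is compact by Theorem \ref{t:energy}. At each $y\in\partial^*\Omega$ we have $\theta(y,s)\to0$ and $e(y,s)\to\nu(y)$ as $s\to0$. So for every unit vector $e$, the function $F(z)=e\cdot z$ on $\Sigma$ satisfies $\Lip F(y)\le|\nu(y)-e|$.

Let $r_Q$ be small, and let $A$ be a large constant. Take for $e$ a value of $\nu$ at a point of $AB_Q$ where $g$ does not exceed its mean over $AB_Q$. By Theorem \ref{t:known}(b), some level hyperplane $L$ of $F$ satisfies
\[
\fint_{3B_Q}\dist(\cdot,L)\,d\sigma\le Cr_Q\fint_{AB_Q}|\nu-e|\,d\sigma\le Cr_Q^2\fint_{AB_Q}g\,d\sigma .
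\]
By Ahlfors regularity and Lemma \ref{l:rec}, the hypothesis of Lemma \ref{l:sum} holds with
\[
a_Q=Cr_Q\fint_{AB_Q}g\,d\sigma .
\]
For $y\in\Sigma\cap B_Q$ we have $a_Q\le Cr_Q\mathcal Mg(y)$. Therefore
\[
\#\{Q:a_Q>t\}\le C\int\sum_{k:\ 2^k\le C\mathcal Mg(y)/t}2^{k(n-1)}\,d\sigma(y)\le Ct^{1-n}\int(\mathcal Mg)^{n-1}d\sigma .
\]
So the $j$th largest $a_Q$ is $O(j^{-1/(n-1)})$. Lemma \ref{l:sum} with $s=1$ and \eqref{KF1} now give
\[
m|\lambda_m|\le\sum_{j\le m}|\lambda_j|\le Cm^{1-1/(n-1)},
\]
which is (i).
\end{proof}

\end{document}
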